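\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,centering]{geometry}
\usepackage{lmodern,mathrsfs,amsmath,amssymb,enumitem,hyperref}
\setlist[enumerate]{label={\upshape(\arabic*)},leftmargin=*}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbf P}
\newcommand{\A}{\mathbf A}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\RR}{\mathbf R}
\newcommand{\OO}{\mathcal O}
\newcommand{\CC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\sX}{\mathscr X}
\newcommand{\sD}{\mathscr D}
\newcommand{\Gm}{\mathbf G_{\mathrm m}}
\newcommand{\ba}{\boldsymbol a}
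\newcommand{\bt}{\boldsymbol\tau}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pol}{Pol}

\title[Rational and Campana points on character varieties]
{Rational and Campana points on character varieties of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14G12; Secondary 14G05, 14F22, 14M35}
\keywords{Character varieties, Campana points, weak and strong approximation, Brauer--Manin obstruction}

\begin{document}

\begin{abstract}
We prove Colliot-Th\'el\`ene's conjecture for the relative $\SL_2$-character varieties of surfaces, in every genus and over every number field. We then show that the Brauer--Manin obstruction also governs strong approximation for Campana points on any smooth compactification, with any finite weights at infinity.
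\end{abstract}

\maketitle

\section{Introduction}

Fix a number field $k$ and a compact connected oriented surface $\Sigma$ of genus $g$ with boundary circles $c_1,\dots,c_n$, where $n\ge0$ and
\[
 d=3g-3+n\ge1.
\]
For $\ba=(a_1,\dots,a_n)\in k^n$, the relative character variety is
\[
 U=U(\Sigma,\ba)=
 \{\rho\in\Hom(\pi_1\Sigma,\SL_2):\tr\rho(c_i)=a_i\text{ for all }i\}/\!/\SL_2,
\]
with its reduced structure. It is a geometrically integral affine $k$-variety of dimension $2d$; see \cite[Theorem~1.1]{Wh1} for $n\ge1$ and \cite{RBC} for $n=0$. The one-holed torus gives the Markoff surface
\begin{equation}\label{eq:markoff}
 x^2+y^2+z^2-xyz=a_1+2.
\end{equation}
We leave out one case throughout, namely \eqref{eq:markoff} with $a_1=2$. This is the Cayley cubic, all of whose characters are reducible. In every other case the generic character is irreducible. It therefore determines a quaternion class $\cB\in\Br(k(U))$.

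Work on the arithmetic of these varieties has concentrated on integral points. The local--global behaviour of \eqref{eq:markoff} is the subject of \cite{GS,CTWX}. In general, Whang showed that $U$ is log Calabi--Yau when $n\ge1$, and described its integral points in terms of mapping class group orbits \cite{Wh1,Wh2}. Coccia and Litt \cite{CL} proved that integral points become Zariski dense over a finite extension; see \cite{OAI} for higher rank.

For rational points, Colliot-Th\'el\`ene \cite{CT03} conjectured that $X(k)$ is dense in $X(\A_k)^{\Br(X)}$ for every smooth projective rationally connected variety $X$. For models of $U$ with $d=1$, this follows from the theory of conic bundle surfaces \cite{CTSSD,CT90,SS}. For closed surfaces, Rapinchuk, Benyash-Krivetz and Chernousov \cite{RBC} proved unirationality over $\QQ$. Our first theorem settles the conjecture for the whole family and identifies the obstruction.

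\begin{thm}\label{thm:rational}
Let $X$ be a smooth projective $k$-variety birational to $U$.
\begin{enumerate}
\item The variety $X$ is $k$-unirational, and $X(k)$ is dense in $X(\A_k)^{\Br(X)}$.
\item If $d\ge2$, then $\Br(X)\subset\Br(k)+\ZZ\cB$. If $\Sigma$ is closed, then $\Br(X)=\Br(k)$.
\end{enumerate}
\end{thm}

Campana points \cite{Cam} may meet a boundary divisor modulo a prime, but only to high order. Their abundance is a hypothesis in the Manin-type conjecture of \cite{PSTVA}, and Nakahara and Streeter \cite{NS} related it to weak approximation. Approximation theorems are known for several orbifolds on projective space \cite{NS,WeiP}. Markoff orbifolds were considered by Mitankin and Uhlemann \cite{MU}. Wei \cite{WeiM} proved Campana strong approximation with the Brauer--Manin obstruction for smooth projective generalized Markoff surfaces with a hyperplane section as boundary.

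By a \emph{compactification} of $U$ we mean a smooth projective $k$-variety $X$ and a reduced divisor $D=\sum_iD_i$, together with a proper birational morphism $X\setminus D\to U$. No condition is placed on the singularities of $D$. Given weights $m_i\in\ZZ_{\ge1}\cup\{\infty\}$, put
\[
 \Delta=\sum_i\Bigl(1-\frac1{m_i}\Bigr)D_i.
\]
The Campana adelic space $(X,\Delta)(\A_k)$ is the restricted product of the $X(k_v)$ with respect to the sets of local Campana points.

\begin{thm}\label{thm:main}
For every compactification $(X,D)$ of $U$, there is a point $o\in D(k)$ with the following property. If $m_i<\infty$ whenever $o\in D_i$, then
\[
 \overline{(X\setminus D)(k)}=(X,\Delta)(\A_k)^{\Br(X)}
\]
in $(X,\Delta)(\A_k)$. In particular, this equality holds for every choice of finite weights.
\end{thm}

The hypothesis on the weights cannot be omitted, since the integral points of \eqref{eq:markoff} fail strong approximation off every finite set of primes \cite[Theorem~1.1]{CTWX}. When $X$ is the smooth cubic surface defined by \eqref{eq:markoff} and all weights are finite, Theorem~\ref{thm:main} is contained in \cite[Corollary~1.2]{WeiM}.

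We prove Theorem~\ref{thm:rational} by induction on $d$. The trace of a separating curve fibres $X$ over $\PP^1$. Its general fibre is a conic bundle with unramified class over a product of two smaller character varieties. Its non-split fibres lie over a set of degree at most two, so a theorem of Harpaz, Wei and Wittenberg \cite{HWW} applies.

For Theorem~\ref{thm:main}, we move a rational point along orbits of Goldman's twist flows \cite{Gol86}, which are one-dimensional tori. As in \cite{WeiM}, we use weak approximation on conics with two points at infinity, and we obtain large multiplicities by forcing the poles into a vertex of the boundary. On an arbitrary compactification there is no evident vertex. We find one by using the fact that the space of measured laminations has the same dimension as $U$. It follows that, for a suitable curve $\gamma$, all general twist orbits along $\gamma$ have the same limit point $o$. Finitely many further twists make the trace of $\gamma$ non-integral at every prime where the character has a pole. A last twist along $\gamma$ then brings all poles to $o$.

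\begin{cor}\label{cor:main}
Let $(X,D)$ be a compactification of $U$. The point $o$ of Theorem~\ref{thm:main} can be chosen so that the following statements hold.
\begin{enumerate}
\item If $Z\subset D$ is closed and $o\notin Z$, then $(X\setminus Z)(k)$ is dense in $(X\setminus Z)(\A_k)^{\Br(X)}$, archimedean places included.
\item If all weights are finite and $S$ is a sufficiently large finite set of places, then the $S$-Campana points of $(X,\Delta)$ do not form a thin subset of $X(k)$.
\item If $\Sigma$ is closed and all weights are finite, then $(X\setminus D)(k)$ is dense in $(X,\Delta)(\A_k)$.
\end{enumerate}
\end{cor}

Section~\ref{sec:prelim} contains the definitions and the results we quote. Section~\ref{sec:glue} studies pants decompositions and twist curves. Theorem~\ref{thm:rational} is proved in Section~\ref{sec:cut}, and Theorem~\ref{thm:main} and its corollary in Section~\ref{sec:poles}.

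\section{Notation and preliminaries}\label{sec:prelim}

All fields have characteristic zero. Finite sets of places denoted by $S$ contain the archimedean places. For a finite place $v$, we write $\OO_v$ for the ring of integers of $k_v$, $\pi_v$ for a uniformizer and $\ord_v$ for the valuation.

\subsection{Campana points}

Let $(X,D)$ and $\Delta$ be as above, and choose a projective flat model $\sX$ of $X$ over $\OO_S$. For $v\notin S$, a point $y\in X(k_v)$ defines a section of $\sX_{\OO_v}$. If $E\subset X_{k_v}$ is a prime divisor, pull back the ideal of its closure along this section, and let $n_v(E,y)\in\ZZ_{\ge0}\cup\{\infty\}$ be the valuation of the resulting ideal.

Following \cite[Definition~2.4]{NS}, let $\CC_v$ be the set of $y\in X(k_v)$ such that, for every $i$ and every $k_v$-irreducible component $E$ of $D_i$,
\[
 n_v(E,y)=0,\qquad\text{or}\qquad m_i<\infty\ \text{ and }\ n_v(E,y)\ge m_i.
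\]
This set is open, because membership depends only on $y$ modulo a fixed power of $\pi_v$. A rational point lying in $\CC_v$ for all $v\notin S$ is an \emph{$S$-Campana point}. Put
\[
 (X,\Delta)(\A_k)=\prod_v{}'\,\bigl(X(k_v),\CC_v\bigr).
\]
This topological space is independent of $S$ and $\sX$. It maps continuously to $X(\A_k)$, and $(X,\Delta)(\A_k)^{\Br(X)}$ denotes the inverse image of the Brauer--Manin set. The latter is closed and contains $(X\setminus D)(k)$.

\begin{defn}[{\cite[Definition~2.1]{WeiM}}]
The pair $(X,\Delta)$ has \emph{Campana strong approximation with the Brauer--Manin obstruction} if $(X\setminus D)(k)$ is dense in $(X,\Delta)(\A_k)^{\Br(X)}$.
\end{defn}

\subsection{Conics and fibrations}

A smooth projective rationally connected $k$-variety $X$ has property (BM) if $X(k)$ is dense in $X(\A_k)^{\Br(X)}$. For such varieties $\Br(X)$ is finite modulo constants, the Brauer--Manin set is open, and (BM) is a birational invariant; see \cite[\S2]{Wit}. A variety is \emph{split} if it has a geometrically integral open subscheme.

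\begin{thm}\label{thm:quoted}
Let $X$ be a smooth projective irreducible $k$-variety, and let $f:X\to\PP^1_k$ be a dominant morphism with rationally connected geometric generic fibre. Then $X$ has property \textup{(BM)} in each of the following cases:
\begin{enumerate}
\item $f$ is a conic bundle with at most five singular geometric fibres;
\item the closed points with non-split fibre have total degree at most two, and the fibre $X_c$ has property \textup{(BM)} for all but finitely many $c\in\PP^1(k)$.
\end{enumerate}
\end{thm}

Part~(1) combines \cite{CTSSD,CT90,SS}; see the introduction of \cite{BMS}. Part~(2) is \cite[Theorem~1.3(i)]{HWW}.

We use the following standard facts, which can be found in \cite{CTS}. The symbol $\partial$ denotes a residue map.

\begin{lem}\label{lem:conic}
Let $F$ be a field.
\begin{enumerate}
\item Let $Y$ be a smooth integral $F$-variety, and let $C$ be a smooth conic over $F(Y)$ with class $\omega$. The map $\Br(F(Y))\to\Br(C)$ is surjective with kernel $\ZZ\omega$. If the image of $\xi\in\Br(F(Y))$ is unramified over $F$, then $\partial\xi\in\{0,\partial\omega\}$ along every prime divisor of $Y$.
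\item A class in $\Br(F(\tau))$ with no residues on $\PP^1_F$ is constant. For any class, the corestrictions to $F$ of its residues have sum zero.
\end{enumerate}
\end{lem}

\subsection{Characters and quaternion algebras}

For a loop $\alpha$ on $\Sigma$, let $t_\alpha$ be its trace function on $U$. An \emph{essential curve} is a simple closed curve which is neither contractible nor parallel to the boundary. The traces of essential curves generate the coordinate ring of $U$ \cite{CM}. We write $i(\alpha,\beta)$ for the geometric intersection number.

Put $\kappa(x,y,z)=x^2+y^2+z^2-xyz-4$. For $A,B\in\SL_2$ we have
\[
 \kappa(\tr A,\tr B,\tr AB)=\tr[A,B]-2,
\]
and this vanishes exactly when $A$ and $B$ have a common eigenvector over an algebraic closure. The three traces identify the character variety of a free group of rank two with affine $3$-space; see \cite{Gol09}. In particular, the relative character variety of a pair of pants is a point. A character $\chi$ of any group is irreducible if and only if $\chi([\alpha,\beta])\ne2$ for some $\alpha,\beta$.

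Let $\chi$ be an irreducible character with values in a field $K$. There are a quaternion $K$-algebra $B_\chi$ and a representation $\rho_\chi$ into $\SL_1(B_\chi)$ with reduced trace $\chi$, and this pair is unique up to a unique isomorphism. One takes the $K$-span of the image of a representation over $\overline K$; see \cite[Chapter~3]{MR}. Moreover,
\begin{equation}\label{eq:symbol}
 B_\chi\simeq\bigl(\chi(\alpha)^2-4,\ \chi([\alpha,\beta])-2\bigr)
\end{equation}
whenever both entries are nonzero. The algebra splits if some non-central $\rho_\chi(\alpha)$ has its eigenvalues in $K$.

\begin{lem}\label{lem:unramified}
Let $R\supset\QQ$ be a discrete valuation ring with fraction field $K$. The algebra $B_\chi$ is unramified at $R$ in each of the following cases:
\begin{enumerate}
\item $\chi(\alpha)\notin R$ for some $\alpha$;
\item $\chi$ takes values in $R$, and $\chi([\alpha,\beta])-2\in R^\times$ for some $\alpha,\beta$.
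\end{enumerate}
\end{lem}

\begin{proof}
In case~(1), $\chi(\alpha)^2-4$ is a nonzero square in the completion of $K$, so $B_\chi$ splits there. In case~(2), the Cayley--Hamilton identity shows that $1,\rho_\chi(\alpha),\rho_\chi(\beta),\rho_\chi(\alpha\beta)$ span an $R$-order. The determinant of its trace form is $-(\chi([\alpha,\beta])-2)^2$. This is a unit, so the order is Azumaya.
\end{proof}

\section{Gluing and twisting}\label{sec:glue}

In this section $U$ is defined over an arbitrary field $F$ containing the $a_i$.

\subsection{Pants decompositions}

Let $p_1,\dots,p_d$ be essential curves cutting $\Sigma$ into pairs of pants, and put
\[
 q=(t_{p_1},\dots,t_{p_d}):U\longrightarrow\A^d=\Spec F[\tau_1,\dots,\tau_d].
\]
For each piece $\Pi$, evaluating $\kappa$ on its three boundary traces gives a polynomial $\kappa_\Pi$ in the $\tau_j$. If some $p_j$ occurs exactly once in the boundary of $\Pi$, then $\kappa_\Pi$ is monic of degree two in $\tau_j$. Otherwise $\Sigma$ is a one-holed torus and $\kappa_\Pi=(a_1-2)(a_1+2-\tau_1^2)$. Thus $\kappa_\Pi\ne0$ in all cases.

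Let $G\subset\A^d$ be the dense open set where all $\kappa_\Pi$ and all $\tau_j^2-4$ are nonzero. A point of $G$ determines an irreducible character on each piece.

\begin{lem}\label{lem:glue}
Let $K/F$ be an extension and let $\bt\in G(K)$. Suppose that the quaternion algebras of all pieces split over $K$. Suppose also that each $\tau_j^2-4$ is a square in $K$, except possibly for $j=1$ when $p_1$ is separating. Then there are one-dimensional $K$-tori $T_j$ and a family of representations into $\SL_2$, parametrized by $T_1\times\dots\times T_d$, whose character defines a surjective morphism
\[
 T_1\times\dots\times T_d\longrightarrow q^{-1}(\bt).
\]
\end{lem}

\begin{proof}
Each piece carries a rank-two local system over $K$ with a volume form and the prescribed character. The two restrictions to $p_j$ have the same trace, different from $\pm2$, so they are isomorphic. If $\tau_j^2-4$ is a square, rescaling one eigenline makes the isomorphism preserve the volume forms. In the exceptional case, we glue along $p_1$ last and first rescale the volume form on one of its two sides.

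The volume-preserving gluings along $p_j$ now form a trivial torsor under the centralizer $T_j$ of the monodromy in $\SL_2$. This gives the family. An irreducible local system on a piece is determined over an algebraically closed field by its boundary traces. Hence every geometric point of $q^{-1}(\bt)$ occurs.
\end{proof}

\begin{cor}\label{cor:glue}
The variety $U$ is $F$-unirational. Its generic character is irreducible on every piece of every pants decomposition. For each essential curve $\gamma$, the function $t_\gamma^2-4$ is not a square in $\overline F(U)$.
\end{cor}

\begin{proof}
Applying Lemma~\ref{lem:glue} over algebraically closed fields shows that $q$ is dominant with geometrically irreducible generic fibre. Dominance gives the second assertion. Moreover, $\overline F(\tau_1,\dots,\tau_d)$ is algebraically closed in $\overline F(U)$, and taking $p_1=\gamma$ gives the third. For the first, apply the lemma to $K=F(\lambda_1,\dots,\lambda_d)$ and $\tau_j=\lambda_j+\lambda_j^{-1}$.
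\end{proof}

\subsection{Twist curves}

Let $\gamma$ be an essential curve, and let $\chi\in U(K)$ be irreducible with $\chi(\gamma)\ne\pm2$. Write $\rho=\rho_\chi$, and let $T$ be the norm-one torus of the quadratic \'etale algebra $K[\rho(\gamma)]\subset B_\chi$. For $u\in T$, we cut along $\gamma$ and reglue by $u$, as in \cite{Gol86}.

Explicitly, if $\gamma$ separates, then $\pi_1\Sigma=\Gamma'*_{\langle\gamma\rangle}\Gamma''$. We keep $\rho$ on $\Gamma'$ and replace it by $u\rho u^{-1}$ on $\Gamma''$. Otherwise $\pi_1\Sigma$ is an HNN extension of a group $\Gamma'\ni\gamma$, with a stable letter $b$ such that $b^{-1}\gamma b\in\Gamma'$. We keep $\rho$ on $\Gamma'$ and replace $\rho(b)$ by $u\rho(b)$. The boundary traces do not change, so we obtain a $K$-morphism
\[
 \theta:T\longrightarrow U_K,\qquad\theta(1)=\chi.
\]
We call it the \emph{$\gamma$-twist curve} through $\chi$. The smooth completion $\overline T$ is isomorphic to $\PP^1_K$. Its two geometric points outside $T$ are the \emph{ends}. The torus splits, and the ends become rational, over $K(\sqrt{\chi(\gamma)^2-4})$.

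The relation between pole orders and intersection numbers is familiar; see \cite{MS} for closed surfaces. We give a proof valid for all boundary traces.

\begin{lem}\label{lem:degree}
Let $\alpha$ and $\gamma$ be essential curves. For every $\chi$ in a suitable dense open subset of $U$, the restriction of $t_\alpha$ to the $\gamma$-twist curve through $\chi$ has order $-i(\alpha,\gamma)$ at both ends.
\end{lem}

\begin{proof}
We work over an algebraically closed field. Put $r=i(\alpha,\gamma)$. If $r=0$, the restriction is constant, and it suffices to require $\chi(\alpha)\ne0$. Assume $r>0$, and put the curves in minimal position.

Along $\gamma$, the local system is a sum of eigenlines $\cL_+\oplus\cL_-$. An element $u\in T$ acts on them by $s$ and $s^{-1}$, where $s:T\simeq\Gm$. Let $\epsilon_j=\pm1$ be the sign of the $j$-th crossing, with $j\in\ZZ/r$. Let $\alpha_j$ be the arc of $\alpha$ from this crossing to the next, and let $M_j$ be parallel transport along it. With a suitable orientation of $\gamma$,
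\[
 t_\alpha(\theta(u))=\tr\bigl(M_ru^{\epsilon_r}\cdots M_1u^{\epsilon_1}\bigr).
\]
This is a Laurent polynomial in $s$ with exponents in $[-r,r]$. The coefficient of $s^{\pm r}$ is the product of the components
\begin{equation}\label{eq:component}
 \cL_{\pm\epsilon_j}\longrightarrow\cL_{\pm\epsilon_{j+1}}
\end{equation}
of the maps $M_j$.

Cut $\Sigma$ along $\gamma$. Let $\Pi_j$ be a regular neighbourhood of the union of $\alpha_j$ and the copies of $\gamma$ which it meets. This is a pair of pants. Suppose that one of the components \eqref{eq:component} vanishes.
\begin{itemize}
\item If $\epsilon_j=\epsilon_{j+1}$, the arc joins the two different copies of $\gamma$, and $M_j$ carries an eigenline on one copy to an eigenline on the other.
\item If $\epsilon_j=-\epsilon_{j+1}$, both endpoints lie on the same copy, and $M_j$ preserves $\cL_+$ or $\cL_-$.
\end{itemize}
In both cases the local system is reducible on $\Pi_j$.

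No boundary circle of $\Pi_j$ bounds a disc. Indeed, this would make $\Sigma$ a closed torus in the first case, and would give a bigon between $\alpha$ and $\gamma$ in the second. Hence $\Pi_j$ is isotopic to a piece of a pants decomposition. By Corollary~\ref{cor:glue}, the characters which are irreducible on all $\Pi_j$ form a dense open set. On this set both extreme coefficients are nonzero.
\end{proof}

\section{Cutting along a separating curve}\label{sec:cut}

We continue over an arbitrary field $F$. Let $\delta$ be a separating essential curve, with sides $\Sigma_1$ and $\Sigma_2$. Such a curve exists unless $\Sigma$ is a one-holed torus. The invariants $d_1,d_2$ of the two sides satisfy $d_1+d_2=d-1$. Choose a smooth projective model $X$ of $U$ on which $t_\delta$ extends to a morphism
\[
 f:X\longrightarrow\PP^1_F,
\]
and let $\tau$ be the coordinate on $\PP^1$.

\subsection{The fibres}

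For $c\in F$, let $U_1$ and $U_2$ be the relative character varieties of the two sides, with trace $c$ along $\delta$. A reducible character has the form $\psi+\psi^{-1}$, and the values of $\psi$ on the oriented boundary circles have product one. Hence only finitely many values of $c$, all algebraic over $\QQ(\ba)$, allow a reducible character on $U_1$ or $U_2$. We call $c$ \emph{general} if it differs from these values and from $\pm2$.

For general $c$, let $X_j$ be a smooth projective model of $U_j$, and let $\cB_j$ be the quaternion class of its generic character.

\begin{lem}\label{lem:fibre}
If $c$ is general, then $\cB_j\in\Br(X_j)$. The reduced fibre $U_c=t_\delta^{-1}(c)$ is irreducible and birational to a conic bundle over $Y=X_1\times X_2$ whose generic fibre has class $\cB_1-\cB_2$.
\end{lem}

\begin{proof}
Let $R$ be the local ring of a prime divisor of $X_j$. If all traces lie in $R$, their reductions define a point of $U_j$, hence an irreducible character. Thus one of the two cases of Lemma~\ref{lem:unramified} always applies. Purity gives $\cB_j\in\Br(X_j)$.

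Let $(\chi_1,\chi_2)$ be a point of $U_1\times U_2$ over a field $K$. Let $J$ be the $K$-variety of algebra isomorphisms $B_{\chi_2}\to B_{\chi_1}$ which send $\rho_{\chi_2}(\delta)$ to $\rho_{\chi_1}(\delta)$. By the Skolem--Noether theorem, $J$ is a torsor under a one-dimensional torus. It has a point over an extension of $K$ exactly when the two algebras become isomorphic there. By Lemma~\ref{lem:conic}(1), its completion is the conic with class $[B_{\chi_1}]-[B_{\chi_2}]$.

Van Kampen's theorem gives a morphism from $J$ to the fibre of $U_c\to U_1\times U_2$ over $(\chi_1,\chi_2)$. It is bijective on geometric points, since both $\chi_j$ are irreducible. Thus all fibres are irreducible curves. Every component of $U_c$ has dimension $2d-1=\dim Y+1$, so it dominates $U_1\times U_2$. Therefore $U_c$ is irreducible, and its function field is that of the generic curve $J$.
\end{proof}

When $d\ge2$, we number the sides so that $\Sigma_2$ is not a pair of pants. If $\Sigma_1$ is a pair of pants, we may assume that its boundary traces are $\tau,a_1,a_2$. Let $\cB'\in\Br(F(\tau))$ be its quaternion class, and let $M\subset\A^1_F$ be the zero set of $\kappa(\tau,a_1,a_2)$. If $\Sigma_1$ is not a pair of pants, put $\cB'=0$ and $M=\varnothing$. In both cases $M$ has degree at most two, and $\cB'$ is unramified on $\PP^1\setminus M$ by Lemma~\ref{lem:unramified}.

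\begin{lem}\label{lem:split}
Suppose that $d\ge2$. The geometric generic fibre of $f$ is unirational. If $\cB'$ is unramified at a closed point $\mathfrak p\in\PP^1_F$, then:
\begin{enumerate}
\item the fibre $X_{\mathfrak p}$ is split;
\item every $\xi\in\Br(F(\tau))$ with $f^*\xi\in\Br(X)+\ZZ\cB$ is unramified at $\mathfrak p$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $C$ be the conic over $F(\tau)$ with class $\cB'$. Choose a pants decomposition with $p_1=\delta$, and put
\[
 K=F(\tau)(C)(\lambda_2,\dots,\lambda_d),\qquad
 \bt=(\tau,\lambda_2+\lambda_2^{-1},\dots,\lambda_d+\lambda_d^{-1}).
\]
Every piece other than $\Sigma_1$ has some $p_j$ with $j\ge2$ in its boundary. Hence the algebras of all pieces split over $K$. The point $\bt$ lies over the generic point of $\A^d$, and one-dimensional tori are rational. Lemma~\ref{lem:glue} therefore gives a dominant rational map over $F(\tau)$
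\begin{equation}\label{eq:dominant}
 C\times\A^{2d-1}\dashrightarrow X_\eta
\end{equation}
to the generic fibre of $f$, under which $\cB$ pulls back to zero. This proves the first assertion.

Put $R=\OO_{\PP^1,\mathfrak p}$. By assumption, $C$ extends to a smooth conic $\mathscr C$ over $R$. Let $R'$ be the local ring of $\mathscr C\times\A^{2d-1}$ at the generic point of its special fibre. A uniformizer of $R$ remains a uniformizer of $R'$, and $F(\mathfrak p)$ is algebraically closed in the residue field of $R'$. By properness, \eqref{eq:dominant} induces a morphism $\Spec R'\to X$ over $\PP^1$.

Since $X$ is regular, the image of the closed point lies in the smooth locus of $X_{\mathfrak p}$. The connected component of this locus containing it has a point over a regular extension of $F(\mathfrak p)$, so it is geometrically integral. This proves~(1).

In~(2), the pullback of $\xi$ to the fraction field of $R'$ lies in $\Br(R')$. Thus $\partial_{\mathfrak p}\xi$ vanishes over a regular extension of $F(\mathfrak p)$, and is therefore zero.
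\end{proof}

\subsection{Weak approximation}

\begin{proof}[Proof of Theorem~\ref{thm:rational}\,\textup{(1)}]
Unirationality is part of Corollary~\ref{cor:glue}. We prove (BM) by induction on $d$, and we may use any smooth projective model.

If $d=1$, the surface $\Sigma$ is a one-holed torus or a four-holed sphere. By \cite{Gol09}, $U$ has an equation
\[
 x^2+y^2+z^2\pm xyz=b_1x+b_2y+b_3z+b_0,\qquad b_i\in k.
\]
Regarded as a conic in $y,z$, it has a discriminant of degree four in $x$. There are thus at most five singular geometric fibres over the projective $x$-line, and Theorem~\ref{thm:quoted}(1) applies.

Let $d\ge2$. By Lemma~\ref{lem:split}, all non-split fibres of $f$ lie over $M$. By Theorem~\ref{thm:quoted}(2), it remains to prove (BM) for almost all $X_c$. We may assume that $c$ is general and that $X_c$ is smooth, rationally connected and birational to $U_c$. By Lemma~\ref{lem:fibre}, we may replace $X_c$ by a smooth projective model $W$ with a morphism $h:W\to Y$ which, over a dense open set $Y^\circ$, is a smooth conic bundle with class
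\[
 \omega=\cB_1-\cB_2\in\Br(Y).
\]

Let $(w_v)\in W(\A_k)^{\Br(W)}$. Take $S$ large enough to contain the places of approximation and to make $\omega$ vanish on $Y(k_v)$ for all $v\notin S$. Since the Brauer--Manin set is open, we may assume that $h(w_v)\in Y^\circ(k_v)$ for $v\in S$.

The projections of $(h(w_v))$ lie in the Brauer--Manin sets of $X_1$ and $X_2$. By induction, there is $y\in Y^\circ(k)$ arbitrarily close to $h(w_v)$ for $v\in S$. At these places, the conic $h^{-1}(y)$ has points close to $w_v$ by the implicit function theorem. At all other places it has points because $\omega(y)$ vanishes locally. The Hasse principle and weak approximation for this conic give the required rational point.
\end{proof}

\subsection{The Brauer group}

Suppose that $\Sigma_1$ is a pair of pants with traces $\tau,a_1,a_2$. The discriminant of $\kappa(\tau,a_1,a_2)$ is $(a_1^2-4)(a_2^2-4)$. If it vanishes, a boundary monodromy is non-central with eigenvalue $\pm1$, and $\cB'=0$. Otherwise \eqref{eq:symbol} gives
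\[
 \cB'=\bigl(a_1^2-4,\ \kappa(\tau,a_1,a_2)\bigr),
\]
whose residue at each point of $M$ is the class of $a_1^2-4$. In both cases $\cB'$ is split by $F(\sqrt{a_1^2-4})$.

\begin{lem}\label{lem:vertical}
In this situation, let $\xi\in\Br(F(\tau))$ be unramified outside $M$. If its residues are killed by adjoining $\sqrt{a_1^2-4}$, then $\xi\in\Br(F)+\ZZ\cB'$.
\end{lem}

\begin{proof}
We use Lemma~\ref{lem:conic}(2). If $M$ is a single rational point, the residue there is zero. Otherwise each residue of $\xi$ is zero or equal to that of $\cB'$. If $M$ consists of two rational points, the two residues are equal. Thus in every case $\xi$ or $\xi-\cB'$ has no residues.
\end{proof}

\begin{prop}\label{prop:brauer}
We have $\Br(X)\subset\Br(F)+\ZZ\cB$ for every smooth projective model $X$ of $U$ in each of the following cases:
\begin{enumerate}
\item $d=1$, the trace $a_n$ is transcendental over a subfield $F_0\subset F$ containing $a_1,\dots,a_{n-1}$, and $F_0(a_n)$ is algebraically closed in $F$;
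\item $d\ge2$.
\end{enumerate}
\end{prop}

\begin{proof}
In case~(1), $X$ is birational to a conic bundle over the $\tau$-line with some class $\omega$. By Lemma~\ref{lem:conic}(1), any element of $\Br(X)$ comes from a class $\xi\in\Br(F(\tau))$ with $\partial\xi\in\{0,\partial\omega\}$ everywhere. We are free to replace $\xi$ by $\xi+\omega$.

For the one-holed torus, take $\tau=x$ in \eqref{eq:markoff}. Then
\[
 \omega=(\tau^2-4,\ a_1+2-\tau^2),\qquad\cB=(\tau^2-4,\ a_1-2).
\]
The class $\omega$ can ramify only at $\tau=\pm2$ and at the single closed point $\tau^2=a_1+2$. We may assume that $\xi$ is unramified at the latter. Its residues at $\pm2$ are then equal, and they are trivial or given by $a_1-2$. Hence $\xi$ or $\xi-\cB$ is constant.

For the four-holed sphere, Lemma~\ref{lem:fibre} over $F(\tau)$ gives $\omega=\cB'-\cB''$, where $\cB''$ belongs to the traces $\tau,a_3,a_4$. If $a_3=\pm2$, then $\cB''=0$. Otherwise $\kappa(\tau,a_3,a_4)$ is irreducible over $F$, so $\cB''$ can ramify at only one closed point, which is not in $M$. We may therefore assume that $\xi$ is unramified outside $M$. Lemma~\ref{lem:vertical} applies, and $\cB'$ pulls back to $\cB$.

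We prove case~(2) by induction on $d$, for all fields at once. Apply Lemma~\ref{lem:fibre} over $F(\tau)$ with $c=\tau$. By Lemma~\ref{lem:conic}(1), a given element of $\Br(X)$ comes from a class $\zeta\in\Br(X_1\times X_2)$.

Let $F'$ be the function field of $X_1$. Since $F(\tau)$ is algebraically closed in $F'$, case~(1) or the induction hypothesis applies to $X_2$ over $F'$. After subtracting a multiple of $\cB_2$, the class $\zeta$ thus comes from a class in $\Br(F')$. That class is unramified on $X_1$, since $X_1\times X_2\to X_1$ is smooth with geometrically integral fibres. It therefore lies in $\Br(F(\tau))+\ZZ\cB_1$. Here we use case~(1) or induction again, unless $X_1$ is a point.

Both $\cB_1$ and $\cB_2$ pull back to $\cB$. Hence our element of $\Br(X)$ lies in $f^*\xi+\ZZ\cB$ for some $\xi\in\Br(F(\tau))$. By Lemma~\ref{lem:split}(2), $\xi$ is unramified outside $M$. If $M$ is empty, $\xi$ is constant. Otherwise, the same lemma over $F(\sqrt{a_1^2-4})$ shows that this extension kills all residues of $\xi$. Lemma~\ref{lem:vertical} completes the proof.
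\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rational}\,\textup{(2)}]
By Proposition~\ref{prop:brauer}, we need only show that $\cB\notin\Br(X)$ when $\Sigma$ is closed. In this case $\pi_1\Sigma$ surjects onto a free group of rank two. The generic character of that group gives an irreducible point $\chi\in U(K)$, where $K=k(x,y,z)$.

The irreducible locus of $U$ is smooth \cite{Gol84}, so we may assume that $X$ contains it. On this locus $\cB$ is represented by an Azumaya algebra, as in the proof of Lemma~\ref{lem:unramified}. Its value at $\chi$ is $(x^2-4,\kappa(x,y,z))$. If $\cB$ belonged to $\Br(X)$, properness would make this value unramified over $k$. But its residue along $\kappa=0$ is the class of $x^2-4$. That class is nontrivial, since it defines the irreducible double cover
\[
 (\lambda,\mu)\longmapsto
 \bigl(\lambda+\lambda^{-1},\ \mu+\mu^{-1},\ \lambda\mu+(\lambda\mu)^{-1}\bigr)
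\]
of the Cayley cubic by $\Gm^2$.
\end{proof}

\section{Poles of trace functions}\label{sec:poles}

From now on the ground field is $k$, and $(X,D)$ is a compactification of $U$.

\subsection{A limit point at infinity}

Let $\ML$ be the space of measured laminations with compact support in the interior of $\Sigma$. We use the following results of Thurston; see \cite{FLP}, \cite[Chapter~3]{PH} and \cite{Luo}.
\begin{itemize}
\item The space $\ML$ is homeomorphic to $\RR^{2d}$, and the positive multiples of essential curves are dense in it.
\item The functions $i(\alpha,\cdot)$ are continuous and homogeneous on $\ML$. Finitely many of them, with $\alpha$ essential, suffice to separate points.
\item Some lamination has positive intersection with every essential curve. The stable lamination of a pseudo-Anosov map is an example.
\end{itemize}
Fix a finite set $\cA$ of essential curves whose traces generate $k[U]$ and for which
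\[
 I:\ML\longrightarrow\RR^{\cA},\qquad\mu\longmapsto(i(\alpha,\mu))_{\alpha\in\cA}
\]
is injective.

\begin{prop}\label{prop:limit}
There exist an essential curve $\gamma$, a point $o\in D(k)$ and a dense open set $V\subset U$, over which $X\setminus D\to U$ is an isomorphism, such that:
\begin{enumerate}
\item $i(\alpha,\gamma)>0$ for every $\alpha\in\cA$;
\item for every $\chi\in V(k)$, the morphism $\overline T\to X$ induced by the $\gamma$-twist curve through $\chi$ sends both ends to $o$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a birational morphism $X'\to X$, with $X'$ smooth and projective, such that the zeros and poles of all $t_\alpha$, $\alpha\in\cA$, lie in a simple normal crossings divisor $\sum_jE_j$. Put
\[
 e_j=(\ord_{E_j}t_\alpha)_{\alpha\in\cA}\in\RR^{\cA}.
\]
Let $\Lambda$ be the union of the finitely many subspaces spanned by fewer than $2d$ of the $e_j$. By invariance of domain, the inverse image under $I$ of each such subspace has empty interior. Hence $I^{-1}(\Lambda)$ is closed and nowhere dense. The laminations for which all coordinates of $I$ are positive form a nonempty open set. We can therefore choose an essential curve $\gamma$ satisfying~(1) with $I(\gamma)\notin\Lambda$.

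Consider the $\gamma$-twist curve through the generic character, over $K=k(U)$. Its ends form one closed point $e\in\overline T$ with residue field
\[
 L=K\Bigl(\sqrt{t_\gamma^2-4}\Bigr).
\]
By Corollary~\ref{cor:glue}, $k$ is algebraically closed in $L$. The composite $T\to U_K\to U$ is dominant, because it sends $1$ to the generic point. It therefore induces a morphism $\overline T\to X'$. Let $o'$ be the image of $e$.

Choose local equations $h_j$ for the components $E_j$ through $o'$. Near $o'$, each $t_\alpha$ is a unit times a Laurent monomial in the $h_j$. Lemma~\ref{lem:degree} gives
\[
 -I(\gamma)=\sum_{E_j\ni o'}\ord_e(h_j)\,e_j.
\]
Since $I(\gamma)\notin\Lambda$, at least $2d=\dim X'$ components pass through $o'$. Thus $o'$ is a closed point. Its residue field is finite over $k$ and embeds in $L$, so $o'\in X'(k)$. Let $o$ be its image in $X$. The $t_\alpha$ are regular on $X\setminus D$ and have poles at $e$, so $o\in D$.

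The generic quaternion algebra and representation, the conic $\overline T$ and the morphism $\overline T\to X$ all spread out over a dense open set $V\subset U$. After shrinking $V$, the ends map to $o$ in every fibre. By the uniqueness of $(B_\chi,\rho_\chi)$, the fibre over $\chi$ is the $\gamma$-twist curve through $\chi$. This proves~(2).
\end{proof}

Put $\cA'=\cA\cup\{\gamma\}$. We shrink $V$ so that, at each of its points, the twist curves along all members of $\cA'$ are defined and Lemma~\ref{lem:degree} holds for all pairs in $\cA'$.

\subsection{Moving the poles}

For a finite place $v$ and $\chi\in U(k_v)$, put
\[
 \Pol_v(\chi)=\{\beta\in\cA':\ord_v\chi(\beta)<0\}.
\]
This set is locally constant in $\chi$. If $\beta\in\Pol_v(\chi)$, the Newton polygon shows that $\lambda^2-\chi(\beta)\lambda+1$ has two distinct roots in $k_v$. The ends of the $\beta$-twist curve are then $k_v$-rational.

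\begin{lem}\label{lem:move}
Let $S$ be a finite set of places, let $\chi\in V(k)$, and let $\alpha\in\cA$. There is $\chi'\in V(k)$, as close as we wish to $\chi$ at $S$, such that for each $v\notin S$,
\[
 \gamma\in\Pol_v(\chi')\qquad\text{or}\qquad
 \alpha\notin\Pol_v(\chi')=\Pol_v(\chi).
\]
\end{lem}

\begin{proof}
Let $\theta:T\to U$ be the $\alpha$-twist curve through $\chi$. Let $\ell$ be the splitting field of $T$, and choose $s:T_\ell\simeq\Gm$. For $\beta\in\cA'$, write
\[
 t_\beta\circ\theta=Q_\beta(s)\in\ell[s,s^{-1}].
\]
By Lemma~\ref{lem:degree}, the extreme exponents of $Q_\gamma$ are $\pm i(\alpha,\gamma)\ne0$. Choose a finite set $S'\supset S$ outside which all coefficients of all $Q_\beta$ are integral and the two extreme coefficients of $Q_\gamma$ are units. Then $\Pol_v(\chi)=\varnothing$ for $v\notin S'$. Put
\[
 S''=\{v\in S'\setminus S:\alpha\in\Pol_v(\chi)\}.
\]
By weak approximation on $\overline T\simeq\PP^1_k$, there is $u\in T(k)$ close to $1$ at $S'\setminus S''$ and close to an end at $S''$. We may also require $\chi'=\theta(u)\in V$, since this excludes only finitely many $u$.

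For $v\in S''$, the value $\chi'(\gamma)$ is large, so the first alternative holds. At the other places of $S'\setminus S$, the second holds by continuity. Finally, let $v\notin S'$ and let $w$ be a place of $\ell$ above it. If $s(u)$ is a unit at $w$, then $\Pol_v(\chi')=\varnothing$. If not, one extreme term of $Q_\gamma(s(u))$ has negative valuation, strictly smaller than that of every other term. Hence $\gamma\in\Pol_v(\chi')$.
\end{proof}

\begin{prop}\label{prop:concentrate}
Let $S$ be a finite set of places, let $\sX$ be a projective flat model of $X$ over $\OO_S$, and let $m\ge1$. Every $\chi\in V(k)$ can be approximated arbitrarily well at $S$ by points $\chi'\in V(k)$ such that, for each $v\notin S$,
\begin{equation}\label{eq:alternative}
 \Pol_v(\chi')=\varnothing\qquad\text{or}\qquad
 \chi'=o\ \text{ in }\sX(\OO_v/\pi_v^m).
\end{equation}
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:move} once for each $\alpha\in\cA$, and fix $v\notin S$. If the first alternative of the lemma occurs at some step, then $\gamma$ stays in $\Pol_v$ at all later steps. If it never occurs, then $\Pol_v$ never changes and contains no member of $\cA$. We may therefore assume that
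\begin{equation}\label{eq:prepared}
 \Pol_v(\chi)=\varnothing\quad\text{or}\quad\gamma\in\Pol_v(\chi)
 \qquad\text{for every }v\notin S.
\end{equation}

Now let $\theta:T\to U$ be the $\gamma$-twist curve through $\chi$. Define $\ell$, $s$ and $Q_\beta$ for this curve as in the preceding proof. The coordinate $s$ identifies $\overline T_\ell$ with $\PP^1_\ell$. By Proposition~\ref{prop:limit}, the induced morphism $\PP^1_\ell\to X$ sends $0$ and $\infty$ to $o$. Choose a finite set $S'\supset S$ such that:
\begin{itemize}
\item $\ell/k$ is unramified outside $S'$;
\item the coefficients of all $Q_\beta$ are integral outside $S'$;
\item the morphism extends to $\PP^1\to\sX$ over the $S'$-integers of $\ell$.
\end{itemize}
Let $S''$ be the set of $v\in S'\setminus S$ with $\Pol_v(\chi)\ne\varnothing$. By \eqref{eq:prepared}, the ends are rational at these places. Choose $u\in T(k)$ close to $1$ at $S'\setminus S''$ and close to an end at $S''$, such that
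\[
 \chi'=\theta(u^m)
\]
lies in $V$. Then $\chi'$ is close to $\chi$ at $S'\setminus S''$ and close to $o$ at $S''$. This gives the approximation at $S$, and \eqref{eq:alternative} at $S'\setminus S$.

Let $v\notin S'$ and let $w\mid v$. If $s(u)$ is a unit at $w$, then $\Pol_v(\chi')=\varnothing$. Otherwise $s(u)^m$ is congruent to $0$ or $\infty$ modulo $\pi_w^m$. Hence $\chi'$ is congruent to $o$ modulo $\pi_w^m$. Since $w$ is unramified over $v$, this is the second alternative in \eqref{eq:alternative}.
\end{proof}

\subsection{Proofs of the main statements}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $o$ from Proposition~\ref{prop:limit}, and let $m$ be at least as large as every finite weight. Let $\sD$ be the closure of $D$ in $\sX$. The traces define a proper morphism $X\setminus D\to\A^{\cA'}$. For all sufficiently large $S$:
\begin{itemize}
\item this extends to a proper morphism $\sX\setminus\sD\to\A^{\cA'}_{\OO_S}$;
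\item the section defined by $o$ avoids the closure of each $D_i$ with $o\notin D_i$.
\end{itemize}

We claim that \eqref{eq:alternative} then implies $\chi'\in\CC_v$. If $\Pol_v(\chi')=\varnothing$, the valuative criterion shows that the section of $\chi'$ avoids $\sD$. Suppose instead that $\chi'$ is congruent to $o$ modulo $\pi_v^m$. If $o\notin D_i$, its multiplicities along the components of $D_i$ are zero. If $o\in D_i$, every geometric component of $D_i$ contains the rational point $o$, because the Galois group permutes these components transitively. All the corresponding multiplicities are thus at least $m\ge m_i$. This proves the claim.

Consider a basic open set
\[
 \prod_{v\in S}\Omega_v\times\prod_{v\notin S}\CC_v
\]
which meets $(X,\Delta)(\A_k)^{\Br(X)}$. Since the $\CC_v$ are open, we may enlarge $S$ until the two conditions above hold. Since $X(\A_k)^{\Br(X)}$ is open, we may also assume that $\Omega_v\subset V(k_v)$ for $v\in S$. Theorem~\ref{thm:rational} provides $\chi\in V(k)$ lying in every $\Omega_v$. Proposition~\ref{prop:concentrate} replaces it by a point $\chi'$ which still lies in every $\Omega_v$ and satisfies \eqref{eq:alternative} outside $S$. By the claim, $\chi'$ belongs to the given open set.
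\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For~(1), enlarge $S$ so that the section of $o$ avoids the closure of $Z$. Either alternative in \eqref{eq:alternative} then makes $\chi'$ an integral point of the complement of this closure, and the preceding proof applies.

For~(2), choose finitely many representatives of $\Br(X)$ modulo constants. For large $S$, they vanish on $X(k_v)$ for all $v\notin S$, and $o$ is an $S$-Campana point. The adelic point equal to $o$ at $S$ and to arbitrary elements of $\CC_v$ elsewhere is then orthogonal to $\Br(X)$. By Theorem~\ref{thm:main}, the $S$-Campana points are dense in $\prod_{v\notin S}\CC_v$. This is Campana weak weak approximation. By \cite[Theorem~1.1]{NS}, it implies that the nonempty set of $S$-Campana points is not thin.

Part~(3) follows from Theorem~\ref{thm:main} and Theorem~\ref{thm:rational}(2).
\end{proof}

\begin{rmk}
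Twisting does not change the algebra $B_\chi$. If the character $\chi$ in Proposition~\ref{prop:concentrate} comes from a representation into $\SL_2(k)$, then so does $\chi'$. The argument relies on two features of rank two: the traces of simple curves generate the coordinate ring, and $\dim\ML=\dim U$. It does not cover character varieties of higher rank.
\end{rmk}

\end{document}
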